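# A vanishing-cycle criterion for smoothing Calabi–Yau threefolds with isolated canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Y be a Calabi–Yau threefold with isolated canonical singularities. Choose a smoothing component at each singular point, and glue in the Milnor fibres to obtain a closed 6-manifold N. We prove that the deformations of Y along these components form a space of pure dimension b₃(N)/2 − 1. We also prove that a general such deformation has no singular point whose vanishing cycles survive in H₃(N). This extends the existence half of Friedman's criterion from nodes to all isolated canonical singularities, without assuming ℚ-factoriality or unobstructedness. The criterion is also necessary for any mixture of toric and unobstructed singularities. We deduce local-to-global theorems for ℚ-factorial Calabi–Yau threefolds and for Fano threefolds.

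## 1. Introduction

Throughout, threefold singularities are isolated, Gorenstein and canonical, hence rational. A projective threefold Y with such singularities is *Calabi–Yau* if ω_Y ≅ O_Y and H¹(O_Y) = 0. It is *Fano* if ω_Y⁻¹ is ample. Homology and cohomology have complex coefficients.

A contraction of a smooth Calabi–Yau threefold gives a geometric transition exactly when its image is smoothable. G. and M. Kapustka [KK] studied the smoothings that follow a primitive contraction of one del Pezzo surface. We study the smoothing problem for arbitrary isolated singularities.

### Previous results

- **Nodes.** Y is smoothable if and only if the exceptional curves of a small resolution satisfy a homology relation with all coefficients nonzero. This is Friedman's theorem [Fr], completed by the unobstructedness results of Kawamata, Ran and Tian.
- **Complete intersections.** Extensions to hypersurface and complete intersection singularities are due to Namikawa–Steenbrink [NS], Gross [Gr], Namikawa [N2], Friedman–Laza [FL] and Tenie [Te].
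- **The ℚ-factorial case.** Gross [Gr] proved smoothability for a class of "good" singularities, and expressed the hope that his hypotheses could be relaxed. Namikawa [N1] treated smoothable singularities that are unobstructed or toric. Imagi [Im] treated singularities for which *every* component of the local deformation space is a smoothing component, and also proved the Fano analogue.
- **Beyond these cases.** Wuebben [W1, W2] gave a necessary and sufficient criterion for nodes together with anticanonical cones over ℙ¹×ℙ¹ and over del Pezzo surfaces of degrees 5, 6 and 7.

### Statement of results

Let B_p be the base of the semiuniversal deformation of a singular point p ∈ Y. Choose a smoothing component S_p ⊂ B_p for each p, with Milnor fibre M_p and link L_p = ∂M_p. Put

$$B=\prod B_p,\qquad S=\prod S_p,\qquad M=\bigsqcup M_p,\qquad L=\bigsqcup L_p .$$

Fix a classifying map φ: Def(Y) → B, and put Def_S(Y) = φ⁻¹(S). We say that Y is *smoothable along S* if this germ contains smooth fibres. Every smoothing of Y is along some S.

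Let N be the closed 6-manifold obtained from Y by replacing a conical neighbourhood of each p by M_p. It exists whether or not Y is smoothable.

Let s ∈ S be near 0, possibly equal to 0, and let q be a singular point of the local fibre over s. Each local branch of S at s smooths q. This gives a Milnor fibre M_q ⊂ M ⊂ N, well defined up to monodromy. We call these the *adjacent Milnor fibres*. Consider the following condition.

> **(V)** For s sufficiently near 0, the map H₃(M_q) → H₃(N) is nonzero for every adjacent Milnor fibre.

For nodes, (V) says that no vanishing sphere is null-homologous. This is a known reformulation of Friedman's relation; compare [STY].

**Theorem A.** *Let Y be a Calabi–Yau threefold, and let S be any choice of smoothing components.*

1. *Every irreducible component Z of Def_S(Y) has dimension b₃(N)/2 − 1.*
2. *For general z ∈ Z, the map H₃(M_q) → H₃(N) is zero for every singular point q of Y_z.*

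*In particular, if (V) holds, then Y is smoothable along S.*

Call p *unobstructed* if B_p is smooth. Examples are complete intersections and Gorenstein singularities of embedding codimension three.

**Theorem B.** *Suppose that each singular point of the Calabi–Yau threefold Y is unobstructed or toric. Then Def_S(Y) is smooth, and Y is smoothable along S if and only if (V) holds.*

The unconditional smoothness of Def_S(Y) was left open in [W2], even for the singularities considered there.

For toric points the criterion is explicit. Such a point is defined by a lattice polygon Q with primitive edges. Its class group, tensored with ℂ, is the space of functions a on the vertices of Q modulo affine functions. A Minkowski decomposition Q = Q₁ + ⋯ + Q_m partitions the counterclockwise oriented edges of Q among the summands. Define

$$\gamma_i(a)=\sum_{e\text{ belonging to }Q_i}\bigl(a(\text{head of }e)-a(\text{tail of }e)\bigr).$$

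**Corollary.** *A Calabi–Yau threefold Y with isolated toric singularities is smoothable if and only if one can choose, at each p, a decomposition Q_p = Σ_i Q_{p,i} into primitive segments and unimodular triangles, and pairwise distinct numbers t_{p,i} ∈ ℂ, such that*

$$\sum_{p,i}t_{p,i}\,\gamma_{p,i}(G)=0\quad\text{for every Weil divisor }G\text{ on }Y.$$

**Theorem C.** *Let Y be a ℚ-factorial Calabi–Yau threefold or any Fano threefold, and let S be any choice of smoothing components.*

1. *Over a general point of each component of Def_S(Y), every singular point q satisfies b₃(M_q) = 0.*
2. *Suppose that each singular point of Y is unobstructed, or is toric, or is a simple elliptic point of some local Cartier divisor. Then Y is smoothable along S. In particular, such a threefold is smoothable if and only if its singularities are.*

**What remains open.** By Theorem C(1), the restriction on singularities in C(2) could be dropped if every smoothing of an isolated canonical Gorenstein threefold singularity had b₃ > 0. I know no counterexample, but I have not proved this. The necessity of (V) is proved only in the setting of Theorem B.

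**Method.** We compute the dimension of an arbitrary smoothing component (§3), and count the equations of Def(Y) over B (§4). This gives a lower bound for the dimension of Def_S(Y). At a general point we compare it with an upper bound for equisingular families (§5). No tangent vector has to be integrated, which is why obstructed singularities cause no difficulty. Passing to an equisingular stratum is an idea from [NS]. The principle that obstructions are local is due to Gross [Gr].

We freely use openness of versality [Bi] and the stability of rational singularities under deformation [El]. Small deformations of Calabi–Yau or Fano threefolds are again of the same kind.

## 2. Local invariants and periods

Let (X,x) be a singularity, with link L, punctured neighbourhood X°, and a generator Ω of ω_X. Since X has depth three, Schlessinger's theorem gives

$$T^1_X=H^1(X^\circ,\Theta)\cong H^1(X^\circ,\Omega^2).$$

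Let π: X̃ → X be a resolution which is an isomorphism over X°, and whose reduced exceptional divisor E has simple normal crossings. Put K^p = Ω^p_{X̃}(log E)(−E). We use these results of Steenbrink [S1, S2]; see also [FL, §1].

- The sheaves R^qπ_*K^p do not depend on π. They vanish for p+q > 3, and for p = 0 < q. The hypercohomology of K^• near E is zero.
- H^q(E, Ω^p(log E)|_E) = Gr_F^p H^{p+q}(L).
- H^i(X̃) → H^i(L) is onto for i ≤ 2, and H³_E(X̃) → H³(X̃) is bijective.

By rationality and the exponential sequence, H¹(L) = 0 and H²(L) is spanned by Chern classes of line bundles on X̃. So H²(L) has type (1,1), and its dual H³(L) has type (2,2). Set

$$\mathcal F=K^2=\Theta_{\tilde X}(-\log E)\otimes\omega_{\tilde X},$$

$$\beta=\dim R^1\pi_*\mathcal F,\qquad \beta'=\dim R^1\pi_*K^1,\qquad \sigma=b_2(L).$$

Contraction with Ω gives an inclusion Θ(−log E) ⊂ 𝓕. It also identifies π_*𝓕 with Θ_X, as one sees on an equivariant resolution.

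The next lemma is essentially known [N1, S3, FL].

**Lemma 1.** *dim T¹_X = β + β′ + σ, and β ≤ β′.*

*Proof.* The spectral sequence with terms R^qπ_*K^p converges to zero. The vanishing statements above therefore force R²π_*K¹ = 0, and force d: R¹π_*K¹ → R¹π_*K² to be onto. Hence β ≤ β′.

Restriction to E now shows that R²π_*Ω¹(log E) = 0 and that R¹π_*Ω¹(log E) has dimension β′+σ. These two spaces are dual to H¹_E(𝓕) and H²_E(𝓕). The local cohomology sequence becomes

$$0\to H^1(\mathcal F)\to T^1_X\to H^2_E(\mathcal F)\to0. \qquad∎$$

Consider a deformation of X over a germ (P,0), possibly nonreduced, with a relative 3-form extending Ω. Along X°, the relative de Rham complex resolves the constant sheaf O_{P,0}. The form therefore has a class

$$\Pi\in H^3(L)\otimes\mathcal O_{P,0},$$

its *period map*. This construction commutes with base change.

**Lemma 2.** *We have Π(0) = 0. Up to sign, dΠ₀ is the Kodaira–Spencer map followed by*

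$$\operatorname{per}:T^1_X\to H^3(L)=H^2(L)^*,\qquad \operatorname{per}(\theta)(c)=\int_L(\theta\lrcorner\,\Omega)\wedge c,$$

*where c runs over Chern forms. The map per is surjective.*

*Proof.* We have Ω∧c = 0 by type, so Π(0) = 0. By Griffiths' formula, the first variation of [Ω] is represented by a form of type (3,0)+(2,1), whose (2,1)-part is ±θ⌟Ω. This gives the derivative.

For η ∈ H¹(X̃, Ω²(log E)), the residue formula identifies ∫_L η∧c, up to a nonzero constant, with the perfect Serre pairing

$$H^1(\Omega^2(\log E)|_E)\times H^1(\Omega^1(\log E)|_E)\to H^2(E,\omega_E)=\mathbb C .$$

The two factors are H³(L) and H²(L). Every element of the first factor comes from some η, because R²π_*𝓕 = 0. ∎

## 3. The dimension of a smoothing component

Let S be a smoothing component of X, with Milnor fibre M. Define

$$V=\operatorname{im}\bigl(H^3(M)\to H^3(L)\bigr),\qquad v=\dim V.$$

Let 2g be the rank of the intersection form on H₃(M). Then b₃(M) = 2g+v. Every period map on S takes values in V, since this holds on the dense set of smooth fibres.

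**Proposition 3.** *dim S = β + g + v.*

This is a threefold counterpart of Wahl's formula for surfaces [Wa]. For complete intersections it follows from [S3].

*Proof.* Choose a one-parameter smoothing t: 𝒳 → Δ in S, and extend Ω to a generator of ω_{𝒳/Δ}. After a base change there is a resolution ρ: 𝒲 → 𝒳, isomorphic away from x, whose central fibre X̃ + ℰ is reduced with simple normal crossings. Here ℰ = ρ⁻¹(x) and E = X̃ ∩ ℰ. Let 𝒢^p be the bundle of relative logarithmic p-forms on 𝒲.

We use two published results.

- Greuel–Looijenga [GL]: dim S = dim coker(Θ_{𝒳/Δ,x} → Θ_{X,x}).
- Steenbrink [S1, §2]: H^i_c(M) → H^i(M) → H^i(L) is an exact sequence of mixed Hodge structures, and

$$\operatorname{Gr}_F^pH^{p+q}(M)=H^q(\mathcal G^p|_{\mathcal E}),\qquad \operatorname{Gr}_F^pH_c^{p+q}(M)=H^q(\mathcal G^p(-\tilde X)|_{\mathcal E}).$$

*Step 1. We have*

$$\rho_*\mathcal G^3(-\mathcal E)=\rho_*\mathcal G^3=\mathcal O_{\mathcal X}\,\Omega,\qquad \rho_*\mathcal G^2(-\mathcal E)=\rho_*\mathcal G^2=\Theta_{\mathcal X/\Delta}\lrcorner\,\Omega. \tag{1}$$

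The inclusions from left to right follow from normality.

By inversion of adjunction [KM, Theorem 5.50], the pair (𝒳,X) is plt. Since K_𝒳 + X is Cartier, all exceptional discrepancies are nonnegative. So, on any log resolution, Ω∧dt/t is a logarithmic 4-form which vanishes, as a logarithmic form, along the divisors over x. This proves the first statement.

A relative vector field ξ lifts to a logarithmic vector field on a functorial log resolution of (𝒳,X,x). There ξ⌟(Ω∧dt/t) is a logarithmic 3-form vanishing along the divisors over x. This property is preserved by pullback and can be tested at generic points of divisors. Passing through a common resolution, we find that it holds on 𝒲. Finally, wedge product with dt/t makes 𝒢² a subbundle of the logarithmic 3-forms. This proves (1).

*Step 2. Euler characteristics.* Since X̃ + ℰ is the divisor of t, there are exact sequences

$$0\to\mathcal G^2\xrightarrow{\,t\,}\mathcal G^2(-\mathcal E)\to\mathcal F\to0,$$

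$$0\to\mathcal G^2(-\mathcal E)\to\mathcal G^2\to\mathcal G^2|_{\mathcal E}\to0 .$$

All higher direct images have finite length. Put χ′ = Σ_{q≥1} (−1)^q dim R^qρ_*. By (1) and [GL], the first sequence gives

$$\dim S+\chi'(\mathcal G^2)-\chi'(\mathcal G^2(-\mathcal E))-\beta=0.$$

By (1), the second gives χ′(𝒢²) − χ′(𝒢²(−ℰ)) = χ(𝒢²|_ℰ). Since M is Stein, H^i(M) = 0 for i > 3. Therefore

$$\dim S=\beta+\dim\operatorname{Gr}^2_FH^3(M)-\dim\operatorname{Gr}^2_FH^2(M).$$

*Step 3. Hodge numbers.* We have H²_c(M) = 0, so H²(M) embeds in H²(L), which has type (1,1). Hence the last term is zero.

Next, 𝒢³(−ℰ) ≅ ω_𝒲(X̃) has no higher direct images, by Grauert–Riemenschneider vanishing on 𝒲 and X̃. With (1), this gives Gr³_F H³(M) = H⁰(𝒢³|_ℰ) = 0.

Let I be the image of H³_c(M) → H³(M). It has dimension 2g. Serre duality on ℰ gives dim Gr^p_F I = dim Gr^{3−p}_F I. So only p = 1, 2 occur, each with dimension g. The quotient H³(M)/I = V has type (2,2). Thus dim Gr²_F H³(M) = g+v. ∎

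## 4. Equations for the global deformation space

Let Y be Calabi–Yau or Fano, with smooth locus U. Let π: Ỹ → Y be a log resolution that is an isomorphism over U, and put

$$\mathcal F=\Omega^2_{\tilde Y}(\log E)(-E)\otimes\pi^*\omega_Y^{-1}.$$

From now on β, g, v and V denote sums over the singular points, and T¹_loc = ⊕T¹_{Y,p}.

In the Calabi–Yau case, fix a global generator Ω of ω_Y and put

$$W=\operatorname{im}\bigl(H^3(U)\to H^3(L)\bigr).$$

By duality, W is the annihilator of the image of H²(U) → H²(L). In the Fano case put W = H³(L). In both cases set

$$w=\dim(V\cap W).$$

We have T¹_Y = H¹(U,Θ). The Leray sequences for π and for U ⊂ Y give exact sequences

$$0\to H^1(\Theta_Y)\to H^1(\mathcal F)\to H^0(R^1\pi_*\mathcal F)\to H^2(\Theta_Y)\xrightarrow{\lambda}H^2(\mathcal F),$$

$$0\to H^1(\Theta_Y)\to T^1_Y\to T^1_{\rm loc}\xrightarrow{\partial}H^2(\Theta_Y).$$

Restriction to U maps the first to the second. Hence

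$$\ker\lambda=\partial\bigl(\operatorname{im}H^0(R^1\pi_*\mathcal F)\bigr),\qquad h^1(\Theta_Y)-\dim\ker\lambda=h^1(\mathcal F)-\beta. \tag{2}$$

In the Fano case H²(𝓕) = 0, by the global vanishing theorem of [S2]. So λ = 0 and ∂ is onto.

In the Calabi–Yau case H²(Ỹ,O) = 0. Also H²(Ỹ) → H²(U) is onto, by the last fact listed in §2. So H²(U) is spanned by divisor classes, and Serre duality gives

$$H^2(\mathcal F)=H^1(\Omega^1_{\tilde Y}(\log E))^*=H^2(U)^*.$$

The class λ∂θ is represented by ∂̄(χ·θ⌟Ω), where χ is a cutoff function near the singular points. Stokes' theorem therefore gives, up to a nonzero constant,

$$\lambda\partial\theta=\operatorname{per}(\theta)\bmod W\ \in\ H^3(L)/W\subset H^2(U)^*. \tag{3}$$

The kernel of H²(U) → H²(L) is spanned by classes from Pic Y. Indeed, H¹(X°,O) = 0, so a line bundle with torsion Chern class on X° has a trivial power there. Combining this with (2), (3) and Lemma 2 gives

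$$\operatorname{im}\partial=\{o\in H^2(\Theta_Y): o\cup c_1(\mathcal L)=0\text{ in }H^3(\mathcal O_Y)\text{ for all }\mathcal L\in\operatorname{Pic}Y\}. \tag{4}$$

The next lemma is Gross's principle, for arbitrary small extensions.

**Lemma 4.** *Let A′ → A be a small extension of Artin local ℂ-algebras, and let Y_A be a deformation of Y over A. If the singular germs of Y_A lift to A′, then so does Y_A.*

*Proof.* Choose a fine Stein cover in which each singular point lies in only one open set. Choose lifts over its members. They are isomorphic on double overlaps, which are smooth and Stein. The failure of the cocycle condition is a class o ∈ H²(Θ_Y). Changing the lifts of the germs by θ ∈ T¹_loc changes o by ∂θ. So it suffices to show that o ∈ im ∂. This is automatic in the Fano case.

In the Calabi–Yau case, every line bundle ℒ on Y extends to Y_A, because H²(O_Y) = 0. Lifting its transition functions as well lifts o to H² of the Atiyah algebra

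$$0\to\mathcal O_Y\to\operatorname{At}(\mathcal L)\to\Theta_Y\to0.$$

Hence o∪c₁(ℒ) = 0, and (4) applies. ∎

Let (D,0) be the base of any versal deformation of Y, and let φ: D → B be any classifying map. Let k be the dimension of the kernel of T₀D → T¹_Y. Put r = dim ker dφ = k + h¹(Θ_Y). Complete φ to a closed embedding

$$D\subset P=B\times\mathbb C^r,$$

with ideal J. Write 𝔪 for the maximal ideal of O_{P,0}. Then (J+𝔪²)/𝔪² is dual to coker dφ ≅ im ∂.

**Lemma 5.** *Any elements of J whose classes span (J+𝔪²)/𝔪² generate J.*

*Proof.* Let J′ be the ideal they generate, and suppose J′ ≠ J. By the lemmas of Nakayama and Krull, J is not contained in J′ + 𝔪J + 𝔪ⁿ for some n. Put I = J + 𝔪ⁿ. Choose a hyperplane I′ ⊂ I containing J′ + 𝔪J + 𝔪ⁿ. Then I′ is an ideal not containing J, and A′ = O_P/I′ → A = O_P/I is a small extension.

The singular germs of the family over A lift to A′, since Spec A′ maps to B. By Lemma 4 and versality, O_D → A lifts to O_D → A′.

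Compare the composite O_P/J′ → O_D → A′ with the quotient map O_P/J′ → A′. Their difference is a derivation into I/I′, so it kills 𝔪². Since J ⊂ J′ + 𝔪², the quotient map kills J. This is a contradiction. ∎

**Proposition 6.** *Every irreducible component of φ⁻¹(S) has dimension at least*

$$k+h^1(\mathcal F)+g+w.$$

*Proof.* Suppose Y is Calabi–Yau. The form Ω extends over D, because H¹(O_Y) = 0. Near each singular point, extend it further to the local family over P. This gives a period map Π: P → H³(L).

Over D, the class Π is the restriction of a class in H³(U)⊗O_{D,0}. So the components of Π mod W lie in J. Their differentials are independent, by Lemma 2. By (2) and (3),

$$\dim\operatorname{im}\partial=\dim\ker\lambda+\dim H^3(L)/W.$$

Lemma 5 now shows that J is generated by the components of Π mod W and by dim ker λ further functions.

On S×ℂ^r, the map Π takes values in V. There the equations Π ≡ 0 mod W amount to only v−w equations. So φ⁻¹(S) is cut out of S×ℂ^r by dim ker λ + v − w functions.

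The last statement also holds in the Fano case, directly by Lemma 5, since there w = v and im ∂ = ker λ.

By Krull's theorem, Proposition 3 and (2), every component has dimension at least

$$(\beta+g+v)+\bigl(k+h^1(\Theta_Y)\bigr)-\dim\ker\lambda-(v-w)=k+h^1(\mathcal F)+g+w. \qquad∎$$

## 5. Proof of Theorems A and C(1)

Let Z be an irreducible component of Def_S(Y), with its reduced structure. By resolution and generic smoothness, Z has a dense open subset which is smooth, meets no other component, and over which the family has a simultaneous log resolution. Take z in this subset and put Y′ = Y_z. In this section, primes mark objects attached to Y′.

The germ (Def(Y),z) is versal for Y′. Let k′ be the dimension of the kernel of its Kodaira–Spencer map.

*Upper bound.* The Kodaira–Spencer map of Z factors as

$$T_zZ\to H^1\bigl(\Theta_{\tilde Y'}(-\log E')\bigr)\to H^1(\mathcal F')\to H^1(U',\Theta)=T^1_{Y'}.$$

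Hence dim Z ≤ k′ + h¹(𝓕′).

*Lower bound.* By openness of versality, (B,φ(z)) is smooth over ∏B_q, where q runs over Sing Y′. Any branch of S at φ(z) is thus the preimage of a product S′ of smoothing components. Near z, the preimage of S′ in Def(Y) is contained in Z. Proposition 6, applied to Y′, gives

$$\dim Z\ge k'+h^1(\mathcal F')+g'+w'.$$

The two bounds together give

$$g'=w'=0,\qquad \dim Z=k'+h^1(\mathcal F'). \tag{5}$$

**Proof of A(2).** The manifold attached to (Y′,S′) is N. Indeed, both manifolds are obtained by gluing a smooth local fibre over S to the same exterior. By Mayer–Vietoris,

$$\operatorname{im}\bigl(H^3(N)\to H^3(M')\bigr)=\{a: a|_{L'}\in W'\}. \tag{6}$$

This space has dimension 2g′+w′, which is zero by (5). Dually, H₃(M′) → H₃(N) is zero.

**Proof of A(1).** Every fibre has H⁰(Θ) ⊂ H⁰(Ỹ,Ω²) = 0. So the Kuranishi family is universal at all nearby points [Bi], and k′ = 0.

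By A(2), the map H³_c(U′) → H³(N) is onto. Dually, H³(N) → H³(U′) is injective. Hence

$$H^3(N)\cong\operatorname{im}\bigl(H^3_c(U')\to H^3(U')\bigr).$$

The right side is a pure Hodge structure of weight three with h^{3,0} = 1. The kernel of H³_c(U′) → H³(U′) is a quotient of H²(L′), so it has type (1,1). Therefore the right side has

$$h^{2,1}=\dim\operatorname{Gr}^2_FH^3_c(U')=h^1(\mathcal F').$$

By (5), b₃(N) = 2 + 2 dim Z. ∎

We also note that for every adjacent Milnor fibre,

$$H_3(M_q)\to H_3(M)\ \text{ is injective.} \tag{7}$$

Indeed, let X_s be the local fibre containing q. Excision gives H₄(M, ⊔M_q) = H₄(X_s), where the union is over Sing X_s. This group vanishes because X_s is Stein of dimension three.

**Proof of C(1).** If Y is Fano, then w′ = v′, so (5) gives b₃(M′) = 0.

If Y is ℚ-factorial and Calabi–Yau, then H²(U) → H²(L) is zero, so W = H³(L). Formula (6), applied to Y, shows that H₃(M) → H₃(N) is injective. Now use (7) and A(2). ∎

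## 6. Unobstructed and toric singularities

We recall Altmann's results [Al]. Let X be toric, with a polygon Q having n edges. Then dim T¹_X = n−3 = σ. The reduced components of its deformation space are the linear spaces

$$\{(t_1,\dots,t_m)\}/\mathbb C(1,\dots,1)\subset T^1_X,$$

one for each maximal lattice decomposition Q = Q₁ + ⋯ + Q_m.

The total space over such a component is the toric variety of the Cayley cone, which is generated by the sets Q_i×{e_i}. The fibres are given by y₁−t₁ = ⋯ = y_m−t_m, where y_i is the monomial dual to e_i.

Consider a point of a fibre at which exactly the y_i with i ∈ I vanish. After inverting the other y_j, one sees that the fibre is locally the toric variety of Σ_{i∈I} Q_i. So all singularities of the fibres are toric. The component is a smoothing component exactly when all Q_i are primitive segments or unimodular triangles. Its discriminant is then the union of the hyperplanes t_i = t_j.

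**Lemma 7.** *Let X be unobstructed or toric, and let S be a smoothing component.*

1. *S is smooth, T₀S contains the image of R¹π_\*𝓕, and per(T₀S) = V.*
2. *If g = 0, then per is injective. In the toric case g = 0 always holds.*
3. *b₃(M) > 0.*
4. *All singular points of fibres over S are again unobstructed or toric.*

*Proof.* In both cases S is smooth, and per(T₀S) ⊂ V because Π(S) ⊂ V.

Suppose X is unobstructed. Then T₀S = T¹_X, so V = H³(L) by Lemma 2. Lemma 1 and Proposition 3 give g = β′. If g = 0, then β = 0 and dim T¹_X = σ, so per is bijective.

Suppose X is toric. Then per is bijective and β = 0, by Lemmas 1 and 2. Thus g+v = dim S ≤ v. This proves (1) and (2).

If b₃(M) = 0, then in either case β = g = v = 0. This gives dim S = 0, which is impossible for a smoothing component. Part (4) follows from openness of versality and the description above. ∎

Now let Y be as in Theorem B, and use the notation of §4 with D = Def(Y). By Lemma 7, Π: S×ℂ^r → V is a submersion of manifolds. Choose a neighbourhood on which it is a linear projection of a ball, in suitable coordinates. Preimages of linear subspaces are then connected manifolds.

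**Lemma 8.** *Let M_q be an adjacent Milnor fibre over s. Suppose that Γ = H₃(M_q) ⊂ H₃(M) lies in the image of H₃(L), and let Γ^⊥ ⊂ V be its annihilator. Then T = Π⁻¹(Γ^⊥) contains (s,0), and all fibres over T are singular.*

*Proof.* The intersection form vanishes on Γ, so g_q = 0. Hence H₃(L_q) → H₃(M_q) is onto.

Let G be the germ of S×ℂ^r at (s,0), and let Π_q: G → H³(L_q) be the period map of q. On smooth fibres, homologous cycles in L_q and in L have equal periods. By continuity, these equalities hold on all of G. So T ∩ G = {Π_q = 0}. In particular, (s,0) ∈ T.

Let ψ: G → B_q be a classifying map. Extend the relative 3-form from the graph of ψ to the family over B_q×G, and let Π̂ be its period map. By Lemma 2, Π̂ vanishes on {0}×G. By Lemma 7, per is injective at q. So (Π̂, pr_G) has injective differential, and is therefore injective near the origin.

It follows that Π_q = 0 exactly where ψ = 0. Thus a nonempty open subset of the connected manifold T lies in the discriminant. The discriminant is closed and analytic, so it contains T. ∎

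**Proof of Theorem B.** By Lemma 7, (2) and (3), the space ∂(T₀S) has dimension dim ker λ + v − w. The Zariski tangent space of Def_S(Y) therefore has dimension

$$r+\dim S-\dim\partial(T_0S)=h^1(\mathcal F)+g+w. \tag{8}$$

This equals the lower bound of Proposition 6. Hence Def_S(Y) is smooth.

Sufficiency of (V) is Theorem A. Suppose (V) fails. Then, for some s in our neighbourhood, Γ = H₃(M_q) maps to zero in H₃(N). By Mayer–Vietoris, every element of Γ comes from a class in H₃(L) which dies in H₃(U). So V∩W ⊂ Γ^⊥, and hence Def_S(Y) ⊂ T. By Lemma 8, it contains no smooth fibre. ∎

**Proof of the Corollary.** We first compute per at one toric point. The i-th coordinate vector ε_i ∈ S_p is tangent to the family of the two-term decomposition Q = Q_i + Q″.

Toric divisors on the total space of that family restrict to the vertex functions a(u+u″) = a_i(u) + a″(u″). These are exactly the functions with γ_i(a) = 0. The corresponding line bundles on X° deform in the direction ε_i, so their Chern classes are annihilated by per(ε_i).

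Hence per(ε_i) = c_iγ_i, and c_i ≠ 0 since per is injective. We have Σε_i = 0, and the only relation among the γ_i is Σγ_i = 0. So all the c_i are equal. After rescaling the coordinates at each p, we obtain per(t) = Σt_iγ_i.

Over a general point of {t_i = t_j} lies the singularity of Q_i + Q_j. Its smoothing component has dimension one, so its vanishing homology Γ_{ij} is a line. Since g = 0, Lemma 8 applies. It shows that Π⁻¹(Γ_{ij}^⊥) is a connected smooth hypersurface in the discriminant, so it is {t_i = t_j}. Differentiating gives Γ_{ij}^⊥ = per{t_i = t_j}.

Every adjacent Milnor fibre contains one of these. By (6), condition (V) therefore says that V∩W lies in none of the finitely many hyperplanes Γ_{ij}^⊥. Equivalently, V∩W contains a vector outside all of them. Since W is the annihilator of the global Weil divisors, this is the stated condition. ∎

**Remark.** Let Y come from a primitive contraction of a smooth del Pezzo surface in a smooth Calabi–Yau threefold Ỹ. Then h¹(𝓕) = h^{2,1}(Ỹ) and w = v. By (8), the transition raises h^{2,1} by g+v. This gives one formula for the increments computed case by case in [KK]. For the cubic surface, for example, g+v = 5+6 = 11.

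## 7. Proof of Theorem C(2)

By Theorem C(1) and Lemma 7, it remains to prove the following.

**Proposition 9.** *Suppose that a Cartier divisor H = {h = 0} ⊂ X has a simple elliptic singularity at x. Then every adjacent Milnor fibre of every smoothing component of X has b₃ > 0.*

*Proof.* Let d be the degree of H. If d ≤ 4, then H and X are complete intersections, and Lemma 7 applies. Assume d ≥ 5.

We use the classical description of the deformations of H [Pi, Me, LW].

- The semiuniversal base has coordinates (j,u), where j lies in a disc, and it is invariant under scaling of the vector u. The fibre over (j,0) is a cone of degree d over an elliptic curve C_j.
- For u ≠ 0 the fibre is Σ∖C_j. Here Σ is a del Pezzo surface of degree d with at most Du Val singularities, and C_j is a smooth anticanonical curve.
- For a smooth fibre F, the natural map from H₂(F,ℤ) to Λ = K_Σ^⊥ has kernel of rank two. The roots of Λ form a system whose components have type A.
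- Restriction of line bundles from the minimal resolution of Σ gives a period homomorphism Λ → Pic⁰(C_j). A root has period zero exactly when it is a combination of exceptional curves. For fixed j, the periods determine the projective point [u] up to finitely many choices.

It follows that each singular point of a small deformation of X either has a simple elliptic section again, or is a hypersurface singularity. So it suffices to treat the Milnor fibre M of a smoothing t: 𝒳 → Δ of X itself.

Extend h to 𝒳, and add to it t times a general linear form. We may then assume that h is a Morse function with distinct critical values on M = X_ε, for a sufficiently small ε ≠ 0. Thus M is obtained from F by attaching 3-cells along vanishing cycles δ₁, …, δ_n. We must show that these cycles are linearly dependent in H₂(F).

The map (h,t): 𝒳 → (ℂ²,0) is a deformation of H. Its classifying map has u = 0 only at the origin, since all other fibres have at most hypersurface singularities. Hence [u] has a point of indeterminacy at the origin.

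Let R ⊂ Λ be the root system generated by the images of the δ_i. Its Weyl group is the monodromy group of this two-parameter family on Λ.

Consider a component R_a of type A_ℓ. Its periods are the differences of points x₀, …, x_ℓ ∈ Pic⁰(C_j). Normalize them by Σx_i = 0. The divisor Σ[x_i] is then a point of |(ℓ+1)[0]| = ℙ^ℓ, defined up to translation by (ℓ+1)-torsion.

Near a nodal fibre h = h₀, the period of the vanishing root is a unit times √(h−h₀), so this divisor extends holomorphically. The possible normalizations therefore form an unramified cover of the punctured ball in ℂ², which is simply connected. We obtain a single-valued map

$$\psi_a=[f_0:\dots:f_\ell].$$

By Levi's extension theorem, the f_i can be taken holomorphic on the ball, with no common zero outside the origin.

We claim that some ψ_a has a base point. Suppose not. The periods on R^⊥ are single-valued, and extend across the origin by Hartogs' theorem. The lattice spanned by R and R^⊥ has finite index in Λ. So the full period homomorphism has only finitely many limits at the origin. Now resolve the indeterminacy of [u]. On some exceptional curve [u] is nonconstant, while j is constant and the periods take finitely many values. This contradicts the last fact in the list, and proves the claim.

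Choose a with all f_i(0) = 0. The nonreduced divisors in |(ℓ+1)[0]| form a hypersurface of degree 2ℓ+2, by Riemann–Hurwitz. Pull back its equation by (f₀, …, f_ℓ). On {t = 0}, the resulting function has an isolated zero of order at least 2ℓ+2. So it has at least 2ℓ+2 zeros on {t = ε}, counted with multiplicity.

Each zero is a nodal fibre whose vanishing cycle maps to R_a. Each zero is simple, because the local equation is the square of the period of that root. Thus at least 2ℓ+2 of the δ_i lie in the preimage in H₂(F) of the span of R_a. That preimage has dimension ℓ+2 < 2ℓ+2. Hence the δ_i are dependent, and b₃(M) > 0. ∎
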